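\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathrm E}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\begin{document}

\begin{center}{\bf\large The Airy Process in a Curved Medium}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}
Polynuclear growth with a constant nucleation rate converges to the Airy process. We find the limit when the rate is any smooth positive function of space and time, at every point outside the cut locus of the origin. It is a stationary process determined by a curvature along the characteristic. The Tracy--Widom law holds all along the characteristic if and only if this curvature vanishes. We also find the limit law of the longest increasing subsequence of a Mallows permutation with $n(1-q)\to\beta$. It is Tracy--Widom only for $\beta=0$, and it approaches the Gaussian law as $\beta\to\infty$.

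\begin{center}{\bf I. Introduction}\end{center}

Pr\"ahofer and Spohn \cite{PS} obtained the Airy process as the limit of the height in the polynuclear growth model (PNG) with constant nucleation rate. This height is the length of the longest increasing chain among Poisson points in a rectangle, so its one-point limit is the distribution $F_2$ of the Baik--Deift--Johansson theorem \cite{BDJ}. Tracy and Widom \cite{TW} gave differential equations for the finite-dimensional distributions, and the full space-time limit is now known to be the directed landscape \cite{DOV,DV}. Much of the interest in these objects comes from the expectation, recalled at the start of \cite{TW}, that they do not depend on the details of the model.

The simplest way to leave the solvable model is to let the nucleation rate be a smooth function $\rho$. Equivalently, one asks for the longest increasing subsequence of a sample from a nonuniform density. Deuschel and Zeitouni \cite{DZ} found the law of large numbers in 1995. Mueller and Starr \cite{MS} found it for Mallows permutations with $n(1-q)\to\beta$. Mallows permutations have $F_2$ fluctuations for $q=1$ and Gaussian ones for fixed $q<1$ \cite{BB}, and the question of the limit law for $q<1$ is raised in \cite{BP}. We know of no limit theorem for the fluctuations when $\beta\ne0$, or when $\rho$ is a smooth density that is not a product.

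We prove both limit theorems. The exponents are the usual ones, but the limit is in general not the Airy process, even for $\rho$ arbitrarily close to a constant. It depends on the curvature of the Lorentzian metric $\rho\,du\,dv$. This geometric reading of the problem is explained by Bachmat \cite{Ba}. The related KPZ equation with time-dependent noise or a quadratic potential was studied in the physics literature by Barraquand, Le Doussal and Rosso \cite{BLR}.

\begin{center}{\bf II. Statement}\end{center}

Let $\rho(u,v)$ be smooth and positive on $\mathbb R^2$, and take a Poisson process of intensity $n\rho$. For $p\le p'$ in the coordinatewise order, let $L_n(p,p')$ be the largest number of its points in an increasing chain from $p$ to $p'$. This is the height at $p'$ of a PNG droplet started at $p$, in light-cone coordinates. By \cite{DZ}, in probability,
\begin{equation}\label{lln}
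n^{-1/2}L_n(p,p')\to2J(p,p'),\qquad J(p,p')=\sup_\gamma\int\sqrt{\rho(\gamma)\,\gamma_1'\,\gamma_2'}\;dt,
\end{equation}
the supremum being over increasing curves from $p$ to $p'$. The function $J$ is the Lorentzian distance. It is continuous, and for $p<p'$ the supremum is attained, necessarily on a smooth geodesic with $\gamma_1',\gamma_2'>0$ \cite{BEE}.

Fix $o<e$, write $J=J(o,e)$, and assume that the maximizer $\gamma$ is unique. Parametrize it on $[0,1]$ so that $\rho(\gamma)\gamma_1'\gamma_2'=J^2$, and continue it slightly as a geodesic. Define $V$ and $g$ by
\[V(t)=-2J^2\,\frac{\partial_u\partial_v\log\rho}{\rho}\,(\gamma(t)),\qquad g''+Vg=0,\quad g(0)=0,\quad g'(0)=1.\]
Thus $V$ is a multiple of the curvature and $g$ is the Jacobi field. We call a continuous function $V$ \emph{admissible} if $g>0$ on $(0,1]$. This is the same as positive definiteness of $\int(y'^2-Vy^2)$ on functions vanishing at $0$ and $1$. We assume that our $V$ is admissible. The two assumptions say that $e$ is not in the cut locus of $o$.

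Let $\LL(x,s;y,t)$ be the directed landscape. The length $|\zeta|$ of a continuous path $\zeta$ is the infimum over partitions of $\sum\LL(\zeta(t_{i-1}),t_{i-1};\zeta(t_i),t_i)$. Put
\[\chi_V(\tau)=\sup_{\zeta(0)=0,\ \zeta(1)=\tau}\Big(|\zeta|+\int_0^1V\zeta^2\,dt\Big),\qquad\chi_V=\chi_V(0).\]
Finally let $N=J\sqrt n$ and $e_n(\tau)=\big(\gamma_1(1+\tau N^{-1/3}),\,\gamma_2(1-\tau N^{-1/3})\big)$.

\step{Theorem 1.} {\it As $n\to\infty$, in the sense of finite-dimensional distributions,
\[N^{-1/3}\big(L_n(o,e_n(\tau))-2N\big)\to\chi_V(\tau).\]
The process $A_V(\tau)=\chi_V(\tau)+\tau^2g'(1)/g(1)$ is finite and stationary.}

\medskip
The variable $\chi_0$ has distribution $F_2$. The Jacobi field measures the departure from it.

\step{Theorem 2.} {\it For every admissible $V$,
\begin{equation}\label{tail}
\lim_{\lambda\to\infty}\frac{\E\,e^{\lambda\chi_V}}{\E\,e^{\lambda\chi_0}}=\frac1{\sqrt{g(1)}}.
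\end{equation}
If $g(1)\ne1$, in particular if $V\not\equiv0$ does not change sign, then no centering and scaling makes $L_n(o,e)$ converge to $F_2$. The limit of $L_n(o,\gamma(T))$ is $F_2$ for every $T\in(0,1]$ if and only if $V\equiv0$.}

\medskip
For example, $F_2$ fails on the unit square for $\rho=e^{\theta uv}$ with any $\theta>0$. At the other extreme we have a normal limit.

\step{Theorem 3.} {\it For the constant potential $V=-\omega^2$, as $\omega\to\infty$, the variance of $\chi_V$ is of order $\omega^{1/3}$ and $\chi_V$ is asymptotically normal.}

\medskip
Constant potentials arise from the Mallows measure, which gives a permutation $w$ of $n$ letters probability proportional to $q^{{\rm inv}(w)}$. Let $J_0=1$ and
\[J_\beta=\beta^{-1/2}\,{\rm arccosh}\,e^{\beta/2}\quad(\beta>0),\qquad J_\beta=|\beta|^{-1/2}\arccos e^{\beta/2}\quad(\beta<0).\]

\step{Theorem 4.} {\it Let $q=e^{-\beta_n/n}$ with $\beta_n\to\beta\in\mathbb R$, and let $N=J_{\beta_n}\sqrt n$. The length ${\rm LIS}(w)$ of the longest increasing subsequence satisfies
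\[N^{-1/3}\big({\rm LIS}(w)-2N\big)\to\chi_V\ \ \mbox{in distribution},\qquad V=-4\beta J_\beta^2.\]}

By Theorems 2 and 3 this limit is $F_2$, up to centering and scaling, only for $\beta=0$, and it tends to the Gaussian law as $\beta\to\infty$. We do not treat sequences with $n(1-q)\to\infty$, and we have no determinant or differential equation for the law of $\chi_V$ when $V\not\equiv0$.

When $\rho$ is a product $\rho_1(u)\rho_2(v)$ we have $V=0$ and $g(t)=t$. Then $A_V$ is the Airy process and Theorem 1 reduces to the results of \cite{BDJ,PS}.

\begin{center}{\bf III. Proof}\end{center}

We start from the convergence of the homogeneous model to the landscape \cite{DV}. In suitable coordinates $\rho$ differs from a constant by $O(N^{-2/3})$ in the region that matters. The main point is that so small a change of intensity has a deterministic effect on the scale $N^{1/3}$. We use the following known facts. The letter $C$ denotes various constants.

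\medskip\noindent(a) Let $\ell$ be the length of the longest chain among Poisson points of intensity one in a rectangle of area $A\ge1$. Then $A^{-1/6}(\ell-2\sqrt A)$ is tight \cite{BDJ}. It exceeds $s$ with probability at most $Ce^{-s/C}$, by the large deviation bound of \cite{Se}.

\medskip\noindent(b) The landscape has these properties \cite{DOV}. It is continuous, stationary in time, independent over non-overlapping time intervals, and satisfies
\[\LL(x,s;y,t)=\max_z\big(\LL(x,s;z,r)+\LL(z,r;y,t)\big),\qquad s<r<t.\]
Any two points are joined by a geodesic, that is, a path whose length is the value of $\LL$. For fixed endpoints it is almost surely unique. For $T>0$ and linear $\psi$, both
\[T^{-1/3}\LL(T^{2/3}x,Ts;T^{2/3}y,Tt)\quad\mbox{and}\quad\LL(x+\psi(s),s;y+\psi(t),t)+2\psi'\Delta x+\psi'^2\Delta t\]
have the law of $\LL$. Here and below $\Delta x=y-x$ and $\Delta t=t-s$. There is a random $K$ with all moments finite such that, for all $R$ and all pairs of points in $S_R=[-R,R]\times[0,1]$,
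\begin{equation}\label{shape}
\big|\LL+(\Delta x)^2/\Delta t\big|\le K\log^2(2+R).
\end{equation}

\noindent(c) Let $\zeta_0$ be the geodesic from $(0,0)$ to $(0,1)$. Conditionally on $\chi_0>s$, the path $2s^{1/4}\zeta_0$ converges in law in $C[0,1]$ to a standard Brownian bridge as $s\to\infty$ \cite{GHZ}. Also $\log\Pr(\chi_0>s)\sim-\frac43s^{3/2}$, the familiar tail of $F_2$.

\step{Coordinates.} The substitution $(u,v)\to(\gamma_1(u),\gamma_2(v))$ preserves the order and turns the intensity into $N^2\tilde\rho$, where
\[\tilde\rho(u,v)=J^{-2}\rho(\gamma_1(u),\gamma_2(v))\,\gamma_1'(u)\,\gamma_2'(v).\]
On the diagonal $\tilde\rho=1$. The diagonal is now the maximizer, so by the first variation the normal derivative of $\tilde\rho$ vanishes there. Also $\partial_u\partial_v\log\tilde\rho=-V/2$ on the diagonal. Hence $\log\tilde\rho(t+z,t-z)=V(t)z^2+O(|z|^3)$.

We give the point $(t+xN^{-1/3},t-xN^{-1/3})$ the label $(x,t)$. For a function $\phi(x,t)$ let $\Pi^\phi$ be a Poisson process of intensity $N^2\exp(N^{-2/3}\phi)\,du\,dv$. We couple these processes so that $\Pi^\phi$ increases with $\phi$, by projecting the points of a three-dimensional Poisson process that lie under the graph of the intensity. Our process is $\Pi^{\phi_N}$, where for each $\sigma>0$ there is $\sigma_0>0$ such that, for large $N$,
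\begin{equation}\label{phi}
|\phi_N(x,t)-V(t)x^2|\le\sigma x^2\qquad(|x|\le\sigma_0N^{1/3},\ 0\le t\le1).
\end{equation}

In the Poisson model a path will mean an increasing polygonal line. If it contains $m$ points of $\Pi^\phi$, not counting its initial point, its \emph{value} is $N^{-1/3}(m-2N\Delta t)$. Values add under concatenation. Let $\LL_N^\phi(p;p')$ be the largest value of a path from $p$ to $p'$, or $-\infty$ if there is no path. The variable in Theorem 1 is $X_N=\LL_N^{\phi_N}(0,0;\tau,1)$.

The theorem of \cite{DV} says that $\LL_N^0\to\LL$ in law, uniformly on compact subsets of $\{s<t\}$. Replacing $N$ by $N\exp(cN^{-2/3}/2)$ shows that $\LL_N^c-c\,\Delta t\to\LL$ in the same sense for each constant $c$.

\step{A uniform bound.} Let $N$ be large, $R\ge1$, and $R,\,|a|,\,|c|^{1/2}\le N^{1/3}$. We claim that outside an event of probability $C(R+|a|)^2e^{-s/C}$, for all pairs of points in $S_R$,
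\begin{equation}\label{unif}
\LL_N^c\le(c+a^2)\Delta t-2a\Delta x+s+CN^{-2/3}\big(R+|a|+|c|^{1/2}\big)^4.
\end{equation}
The argument extends chains to fixed endpoints, as in \cite{BSS}.

Multiply $u$ and $v$ by $N\exp(cN^{-2/3}/2\mp aN^{-1/3})$ respectively. The intensity becomes one. In the new coordinates put $T=(u+v)/2$ and $Y=(u-v)/2$, and let $\ell$ denote chain length. Taylor expansion shows that (\ref{unif}) follows from $\ell(p,p')\le2\Delta T+sN^{1/3}$. The strip $S_R$ is covered by $O(R+|a|)$ boxes of the form $|T|\le C_0N$, $|Y-Y_i|\le N^{2/3}$.

Fix two boxes, with indices $i$ and $j$. Let $E$ be the event that the last inequality fails for some $p$ in the first and $p'$ in the second. By monotonicity of $\ell$ it suffices to bound its probability when $p$ and $p'$ range over finite sets. Let $p_*=(Y_i,-2C_0N)$ and $p_*'=(Y_j,2C_0N)$. By (a) there is $C_1$ such that each of $\ell(p_*,p)$ and $\ell(p',p_*')$ is at least $2\Delta T-C_1N^{1/3}$ with probability at least $1/2$.

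On $E$ choose the earliest offending $p'$. This choice does not depend on the Poisson points after $p'$. So with probability at least $\Pr(E)/2$ some $p$ satisfies $\ell(p,p_*')>2\Delta T+(s-C_1)N^{1/3}$. Choosing the latest such $p$ gives in the same way
\[\Pr\big(\ell(p_*,p_*')>8C_0N+(s-2C_1)N^{1/3}\big)\ge\Pr(E)/4.\]
The rectangle from $p_*$ to $p_*'$ has area at most $(4C_0N)^2$, so $\Pr(E)\le Ce^{-s/C}$ by (a). Summing over $i$ and $j$ proves the claim.

\step{Localization.} Fix $\tau$. For a path from $(0,0)$ to $(\tau,1)$ let $r$ be the maximum of $|x|$ along it. We show that there are $\kappa,\sigma_0>0$ such that
\begin{equation}\label{loc}
\mbox{every path with }R_0\le r\le\sigma_0N^{1/3}\mbox{ has value at most }-\kappa r^2\mbox{ in }\Pi^{\phi_N},
\end{equation}
outside an event whose probability tends to zero as $R_0\to\infty$, uniformly in large $N$.

Since $V$ is admissible, there is $\kappa_1>0$ such that
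\[\int_0^1(y'^2-Vy^2)\ge\kappa_1\max y^2-Cy(1)^2\qquad\mbox{whenever }y(0)=0.\]
To see this, subtract from $y$ the multiple of $g$ that has the same value at $1$. Let $H(v)=\max_{|a|\le M}(2av-a^2)$. Then $H(v)=\bar v^2+2M|v-\bar v|$, where $\bar v$ is $v$ truncated to $[-M,M]$. Put $t_i=i/k$ and $I_i=[t_{i-1},t_i]$. If $M$ and $k$ are large, then
\begin{equation}\label{det}
\int_0^1H(y')-\frac1k\sum_i\max_{s,t\in I_i}V(s)\,y(t)^2\ge\frac{\kappa_1}8
\end{equation}
for all piecewise linear $y$ with $y(0)=0$, $|y(1)|\le1/M$ and $\frac12\le\max|y|\le1$.

Indeed, this is clear if $\int H(y')>\max|V|+\kappa_1$. Otherwise $y$ has bounded total variation, and the integral $y_1$ of the truncation of $y'$ is within $O(1/M)$ of $y$. Then the Riemann sum in (\ref{det}) is close to $\int Vy_1^2$, while $\int H(y')\ge\int y_1'^2$. The preceding inequality, applied to $y_1$, gives (\ref{det}).

Fix such $M$ and $k$, and let $\sigma$ be small. Let $R$ be a power of 2 with $M|\tau|\le R\le2\sigma_0N^{1/3}$. Apply (\ref{unif}) with $s=\sigma R^2$ to the multiples $a$ of $\sigma R$ with $|a|\le MR$ and the multiples $c$ of $\sigma R^2$ with $|c|\le(\max|V|+2)R^2$. Their number does not depend on $R$. If $\sigma_0$ is small the last term in (\ref{unif}) is at most $\sigma R^2$. So, outside an event of probability $O(R^2e^{-\sigma R^2/C})$, we have throughout $S_R$ and for all $|c|\le(\max|V|+1)R^2$
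\begin{equation}\label{H}
\LL_N^c\le c\,\Delta t-R^2\Delta t\;H\Big(\frac{\Delta x}{R\,\Delta t}\Big)+C_M\,\sigma R^2.
\end{equation}

Take a path with $R/2<r\le R$. Cut it at the times $t_i$, and at points where $x$ is largest and smallest in each $I_i$. Let $Ry$ be the linear interpolation of the cut points. By (\ref{phi}), during $I_i$ the Poisson points on the path belong to $\Pi^c$ with $c=R^2(\max_{s,t\in I_i}V(s)y(t)^2+\sigma)$. Adding (\ref{H}) over the at most $3k$ pieces and using (\ref{det}), we find that the value is at most $-R^2(\kappa_1/8-\sigma-3kC_M\sigma)$. We choose $\sigma$ small and sum the exceptional probabilities over $R$. This proves (\ref{loc}).

By (\ref{shape}), inequality (\ref{H}) holds for $\LL+c\,\Delta t$ once $R$ is large. So the same argument shows that almost surely
\begin{equation}\label{locL}
|\zeta|+\int V\zeta^2\le-\kappa r^2\qquad\mbox{whenever }r=\max|\zeta|\mbox{ is sufficiently large}.
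\end{equation}
In particular $\chi_V(\tau)$ is finite.

It remains to exclude $r>\sigma_0N^{1/3}$. By monotonicity and the continuity of $J$, the convergence in (\ref{lln}) is locally uniform. Since $\gamma$ is unique, $J(o,p)+J(p,e)<J$ for $p$ off $\gamma$. Hence, with probability tending to one, the path through a longest chain has $r\le\sigma_0N^{1/3}$.

\step{A constant change of intensity.} We show that for each constant $c$,
\begin{equation}\label{rigid}
\LL_N^c-\LL_N^0-c\,\Delta t\to0
\end{equation}
in probability, uniformly on compact subsets of $\{s<t\}$. We exchange one time interval at a time, a device of Lindeberg that is also applied to the landscape in \cite{DZh}.

Let $(\LL,\LL')$ be a subsequential limit in law of $(\LL_N^0,\,\LL_N^c-c\,\Delta t)$. Each component is a directed landscape, and the pair is independent over non-overlapping time intervals. The smaller of $\Pi^0$ and $\Pi^c$ is obtained from the larger by deleting points independently with probability $(|c|+o(1))N^{-2/3}$. A longest chain of the larger process between fixed endpoints has $(2\Delta t+o(1))N$ points, so it loses $(2|c|\Delta t+o(1))N^{1/3}$ of them. Thus $\LL_N^c-\LL_N^0$ lies between $0$ and $2c\,\Delta t$, up to $o(1)$. By continuity,
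\begin{equation}\label{lip}
|\LL'-\LL|\le|c|\,\Delta t\qquad\mbox{everywhere}.
\end{equation}

Fix $p=(x,s)$ and $p'=(y,t)$, and let $D=\LL'(p;p')-\LL(p;p')$. Divide $[s,t]$ into $k$ equal intervals by times $s_i$. Put $Z_0=\LL(p;p')$, $Z_k=\LL'(p;p')$, and
\[Z_i=\max_z\big(\LL'(p;z,s_i)+\LL(z,s_i;p')\big),\qquad0<i<k.\]
Let $\mathcal G_i$ be generated by both landscapes outside the $i$th interval. By the composition law, $Z_i$ and $Z_{i-1}$ are obtained by applying the same $\mathcal G_i$-measurable maximization to the restrictions of $\LL'$ and $\LL$ to that interval. These restrictions have the same law and are independent of $\mathcal G_i$. Together with (\ref{lip}) this gives
\[\E(Z_i-Z_{i-1}\mid\mathcal G_i)=0,\qquad|Z_i-Z_{i-1}|\le|c|\,\Delta t/k.\]
Let $D_1=D_k=0$, and for $1<i<k$ let
\[D_i=\max_z\big(\LL'(p;z,s_{i-1})+\LL'(z,s_i;p')\big)-\max_z\big(\LL(p;z,s_{i-1})+\LL(z,s_i;p')\big).\]
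This is $\mathcal G_i$-measurable and bounded by $|c|\Delta t$. If $k\to\infty$ and $s_i$ tends to a point of $(s,t)$, then $D_i\to D$ by continuity, (\ref{shape}) and the composition law. So by bounded convergence
\[\E D^2=\sum_i\E\,(D-D_i)(Z_i-Z_{i-1})\le\frac{|c|\,\Delta t}k\sum_i\E|D-D_i|\to0.\]
Hence $\LL'=\LL$, which proves (\ref{rigid}).

\step{Convergence.} For a function $\mathcal M$ of two space-time points define
\[F(\mathcal M)=\max_{|x_i|\le R}\ \sum_{i=1}^k\Big(\mathcal M(x_{i-1},t_{i-1};x_i,t_i)+\frac1kV(t_{i-1})\,x_{i-1}^2\Big),\qquad x_0=0,\ x_k=\tau.\]
This is a continuous functional of $\mathcal M$, so $F(\LL_N^0)\to F(\LL)$ in law. Given $\eps\in(0,1)$, we choose $R$ and $k$ so that, outside events of probability $O(\eps)$ and for large $N$,
\begin{equation}\label{F}
|X_N-F(\LL_N^0)|\le\eps,\qquad|\chi_V(\tau)-F(\LL)|\le\eps.
\end{equation}
This will prove the convergence in Theorem 1, jointly for finitely many $\tau$. In the rest of this step we discard events of probability $O(\eps)$ without comment.

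Taking the $x_i$ on the geodesic of $\LL$ gives a constant $B$, independent of $k$ and of large $R$, with $F(\LL)>-B$. Then also $F(\LL_N^0)>-B$. Fix $R$ so large that (\ref{loc}) and (\ref{locL}) exclude paths that leave $S_R$ and have value above $-B-1$. Let $c_*$ be a constant bounding $\phi_N$ on $S_{R+1}$, and let $\delta$ be small.

Consider a path whose positions $x_i$ at the times $t_i$ all lie in $[-R,R]$. Call it \emph{regular} if during each $I_i$ it stays within $\delta$ of $x_{i-1}$. If it is not regular, cut it at $(x_{i-1},t_{i-1})$ and at the first later point at distance $\delta$. Apply (\ref{unif}) with $s=\sqrt A$, taking $a=\pm A$ on the middle piece and $a=0$ on the other two. The value of the path in $\Pi^{c_*}$ is then at most
\[c_*+3\sqrt A+A^2/k-2A\delta+o(1).\]
For $A$ large and $k\ge A^2$ this is below $-B-1$. So every such path with value above $-B-1$ in $\Pi^{c_*}$ is regular.

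Let $c_i^-$ and $c_i^+$ be the best lower and upper bounds for $\phi_N$ on $[x_{i-1}-\delta,x_{i-1}+\delta]\times I_i$ among the multiples of $\delta$. For large $k$ and $N$ we have $c_i^\pm=V(t_{i-1})x_{i-1}^2+O(\delta)$, and only finitely many values occur.

Now let the $x_i$ attain $F(\LL_N^0)$, and join consecutive ones by optimal paths for $\Pi^{c_i^-}$. By (\ref{rigid}) the total value is $F(\LL_N^0)+O(\delta)$, which exceeds $-B-1$. So the path is regular, and the points counted on it belong to $\Pi^{\phi_N}$. Hence $X_N\ge F(\LL_N^0)-O(\delta)$.

It follows that the optimal path for $X_N$ has value above $-B-1$. So it stays in $S_R$ and is regular. With $x_i$ now denoting its positions, (\ref{rigid}) gives
\[X_N\le\sum_i\LL_N^{c_i^+}(x_{i-1},t_{i-1};x_i,t_i)\le F(\LL_N^0)+O(\delta).\]
This proves the first part of (\ref{F}). The second is proved in the same way, with geodesics as the joining paths and (\ref{shape}) in place of (\ref{unif}).

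\step{Shearing.} For continuous $f$ define $\chi_{V,f}(\tau)$ by adding $\int f\zeta$ to the quantity maximized in $\chi_V(\tau)$. Suppose that $\psi(0)=0$ and $\psi''+V\psi=-f/2$. We claim that, as processes in $\tau$,
\begin{equation}\label{shear}
\chi_{V,f}(\tau+\psi(1))\ \stackrel d=\ \chi_V(\tau)-\psi'(1)\,(2\tau+\psi(1))+\tfrac12\int f\psi.
\end{equation}
This is a form of the statistical tilt symmetry of \cite{SVBO}.

Let $\psi_k$ interpolate $\psi$ linearly at the $t_i$. We apply the second symmetry in (b) on each $I_i$ separately. This gives a new landscape in which the length of every path $\zeta$ is $|\zeta+\psi_k|+2\int\psi_k'\,d\zeta+\int\psi_k'^2$. Substitute $\zeta+\psi_k$ for $\zeta$ and sum by parts. The left side of (\ref{shear}) then has the law of
\[\sup_{\zeta(0)=0,\ \zeta(1)=\tau}\Big(|\zeta|+\int V\zeta^2+\int\zeta\,d\mu_k\Big)+c_k(\tau).\]
Here $c_k(\tau)$ converges to the sum of the last two terms in (\ref{shear}). The signed measures $\mu_k$ have bounded total variation and converge weakly to $(2\psi''+2V\psi+f)\,dt=0$. The near-maximizers for all $k$ are uniformly bounded by (\ref{locL}), and hence equicontinuous by (\ref{shape}). So $\int\zeta\,d\mu_k\to0$ uniformly on them, and (\ref{shear}) follows.

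Taking $f=0$ and $\psi$ a multiple of $g$ shows that $A_V$ is stationary. This completes the proof of Theorem 1. Taking instead $\tau=\psi(1)=0$ gives
\begin{equation}\label{shear0}
\chi_{V,f}\ \stackrel d=\ \chi_V+\tfrac14(f,G_Vf),
\end{equation}
where $G_V$ is the inverse of $-d^2/dt^2-V$ with Dirichlet conditions.

\step{Proof of Theorem 2.} Write $g_V$ for the Jacobi field of $V$. We use the Gelfand--Yaglom formula \cite{GY}
\[\det(I-G_VW)=g_{V+W}(1)/g_V(1).\]
It also gives $\E\exp(\frac12\int Vb^2)=g_V(1)^{-1/2}$ for a standard Brownian bridge $b$ and admissible $V$.

We first show that if $W\ge0$ and $V+W$ is admissible, then for all $\lambda>0$
\begin{equation}\label{mono}
\sqrt{g_{V+W}(1)}\ \E\,e^{\lambda\chi_{V+W}}\le\sqrt{g_V(1)}\ \E\,e^{\lambda\chi_V}.
\end{equation}
We linearize the square by a Gaussian integral. Let $e_j$ be an orthonormal basis of $L^2(0,1)$ consisting of continuous functions. Let $f=\sqrt{2W/\lambda}\,\sum_{j\le m}\xi_je_j$, where the $\xi_j$ are independent standard normals. For every path, $\E_\xi\,e^{\lambda\int f\zeta}$ increases to $e^{\lambda\int W\zeta^2}$ as $m\to\infty$. Hence
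\[e^{\lambda\chi_{V+W}}\le\liminf_m\E_\xi\,e^{\lambda\chi_{V,f}}.\]
By (\ref{shear0}) the expectation of $\E_\xi\,e^{\lambda\chi_{V,f}}$ is $\E\,e^{\lambda\chi_V}$ times
\[\E_\xi\,e^{\lambda(f,G_Vf)/4}\le\det\big(I-\sqrt W\,G_V\sqrt W\big)^{-1/2}.\]
The operator $\sqrt W\,G_V\sqrt W$ is nonnegative, and it is less than $I$ because $V+W$ is admissible. Fatou's lemma now gives (\ref{mono}).

Let $\Pr_\lambda$ be the probability measure with density proportional to $e^{\lambda\chi_0}$. The ratio in (\ref{tail}) equals $\E_\lambda\,e^{\lambda(\chi_V-\chi_0)}$. The measure $\Pr_\lambda$ is the mixture of the conditional laws given $\chi_0>s$, with weight proportional to $e^{\lambda s}\Pr(\chi_0>s)\,ds$. By (c) this weight concentrates at $s\sim\lambda^2/4$, and so $b_\lambda=\sqrt{2\lambda}\,\zeta_0$ converges in law to $b$ under $\Pr_\lambda$. Using $\zeta_0$ as a trial path we get
\begin{equation}\label{low}
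\lambda(\chi_V-\chi_0)\ge\tfrac12\int Vb_\lambda^2.
\end{equation}
The lower bound in (\ref{tail}) follows by Fatou's lemma.

By (\ref{mono}), applied to $\min(V,0)\le V$, it is enough to prove the upper bound for $V\le0$. For continuous $h$ put $f=h\sqrt{2/\lambda}$ and
\[\Delta_h=\lambda(\chi_{0,f}-\chi_0)-\int hb_\lambda\ge0.\]
By (\ref{shear0}),
\[\E_\lambda\,e^{\int hb_\lambda+\Delta_h}=e^{(h,G_0h)/2}=\E\,e^{\int hb}\le\liminf\E_\lambda\,e^{\int hb_\lambda}.\]
So $\Delta_h\to0$ in $\Pr_\lambda$-probability. For any continuous $\psi$ we have $V(\zeta-\psi/\sqrt{2\lambda})^2\le0$, and this gives
\[\lambda(\chi_V-\chi_0)\le\Delta_{V\psi}+\tfrac12\int Vb_\lambda^2+\tfrac12\int|V|\,(b_\lambda-\psi)^2.\]
Since $b_\lambda$ is tight, with high probability the last term is small for some $\psi$ in a fixed finite set. With (\ref{low}) this shows that $\lambda(\chi_V-\chi_0)$ converges in law to $\frac12\int Vb^2$. It is nonpositive, so bounded convergence proves (\ref{tail}).

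By (c), $\log\E\,e^{\lambda\chi_0}\sim\lambda^3/12$. So (\ref{tail}) shows that $\chi_V$ is unbounded above. If some normalization of $L_n(o,e)$ converges to $F_2$, then by convergence of types $\chi_V$ has the law of $\alpha\chi_0+\alpha'$ with $\alpha>0$. Now (\ref{tail}) forces first $\alpha=1$, then $\alpha'=0$, and then $g(1)=1$. But
\[g(1)=1-\int_0^1(1-t)\,V(t)\,g(t)\,dt,\]
which differs from 1 if $V\not\equiv0$ has one sign.

Finally, the arc of $\gamma$ from $o$ to $\gamma(T)$ satisfies our assumptions, with potential $T^2V(Tt)$ and Jacobi field $g(Tt)/T$. If every such arc gives $F_2$, then $g(T)=T$ for all $T$, and so $V\equiv0$. The converse is Theorem 1.

\step{Proof of Theorem 3.} Let $T=\lfloor\omega\rfloor$ and $\theta=\omega^2/T^2\in[1,4]$. The estimates below are uniform in $\theta$. Let $\mathcal M(x,s;y,t)$ be the supremum of $|\zeta|-\theta\int\zeta^2$ over paths from $(x,s)$ to $(y,t)$, and put $M_{s,t}=\mathcal M(0,s;0,t)$. By scaling, $\chi_{-\omega^2}$ has the law of $T^{-1/3}M_{0,T}$.

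Consider a path on $[0,1]$ with $\max|\zeta|=r$ and oscillation $d$. Cutting at its maximum and minimum and using (\ref{shape}) gives $|\zeta|\le3K\log^2(2+r)-d^2$. Also $d^2+\int\zeta^2\ge r^2/2$. For the geodesic from $(x,0)$ to $(y,1)$, the first inequality and (\ref{shape}) give $r^2\le C(1+K^2+x^2+y^2)$. Hence there are i.i.d.\ variables $\Xi_i$, with all moments finite, such that
\[-\Xi_i-C(x^2+y^2)\le\mathcal M(x,i-1;y,i)\le\Xi_i-\tfrac18(x^2+y^2).\]

Let $r<s<t$ be integers. The variable $M_{r,t}$ is the supremum of $\sum_i\mathcal M(x_{i-1},i-1;x_i,i)$ over sequences with $x_r=x_t=0$. Given a sequence, let $s_1<s<s_2$ be the nearest integers on either side of $s$ at which $|x_i|\le B$. Replace $x_i$ by $0$ for $s_1<i<s_2$. The sum decreases by at most
\[\sum_{s_1<i\le s_2}(2\Xi_i-B^2/4)+CB^2.\]
For $B$ large this is controlled by the maxima of two random walks with negative drift, which have all moments. Therefore
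\begin{equation}\label{add}
M_{r,t}-M_{r,s}-M_{s,t}\ \mbox{ is nonnegative and bounded in }L^4.
\end{equation}

In particular $M_{0,T}=M_{0,i-1}+M_{i-1,i}+M_{i,T}+R_i$, with $R_i\ge0$ bounded in $L^4$. So the martingale differences of $M_{0,T}$ over unit time intervals are bounded in $L^4$. Burkholder's inequality gives $\|M_{0,T}-\E M_{0,T}\|_4\le C\sqrt T$.

The conditional expectation of $M_{0,T}-\E M_{0,T}$ given the landscape on $[i-1,i]$ is at least $M_{i-1,i}-C$. Its variance is bounded below, because $M_{0,1}\ge\chi_{-4}$ is unbounded above. These conditional expectations are orthogonal projections onto mutually orthogonal subspaces, so ${\rm Var}\,M_{0,T}\ge T/C$.

Now divide $[0,T]$ into $\lfloor T^{1/4}\rfloor$ blocks of nearly equal integer length. By (\ref{add}), $M_{0,T}$ differs by $O(T^{1/4})$ in $L^2$ from the sum of the independent block values. The two moment bounds, applied to the blocks, give Lyapunov's condition. This proves Theorem 3.

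\step{Proof of Theorem 4.} We may assume $\beta_n\ne0$, since otherwise $w$ is uniform. We write $\beta$ for $\beta_n$. The limiting density, found by Starr \cite{St}, is $\rho=\partial_u\partial_v\Phi$ on the unit square, where
\[e^{-\beta\Phi(u,v)}=1-\frac{(1-e^{-\beta u})(1-e^{-\beta v})}{\theta},\qquad\theta=1-e^{-\beta}.\]
Differentiation gives
\begin{equation}\label{mf}
\rho=\frac\beta\theta\,e^{-\beta(u+v-2\Phi)},\qquad\partial_u\partial_v\log\rho=2\beta\rho.
\end{equation}

In the coordinates $a=(1-e^{-\beta u})/\theta$ and $b=(1-e^{-\beta v})/\theta$ the density is $(\theta/\beta)(1-\theta ab)^{-2}$, a function of $ab$ alone. Along an increasing curve $\sqrt{a'b'}\le(\sqrt{ab}\,)'$, with equality only if $a/b$ is constant. So the diagonal is the unique maximizer. (The same applies to the example $e^{\theta uv}$.) It follows that
\[J=\sqrt{\theta/\beta}\int_0^1\frac{dr}{1-\theta r^2}=J_\beta,\qquad V=-4\beta J_\beta^2<\pi^2,\]
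and $V$ is admissible.

The proof of Theorem 1 used $\rho$ only through (\ref{lln}) and (\ref{phi}), and both remain valid, with the limiting $J$ and $V$, when $\beta_n$ converges. Changing $n$ by $O(n^{0.6})$ changes $2J\sqrt n$ by $o(n^{1/6})$. So it suffices to place a Mallows sample, with probability tending to one, between two independent-point samples from $\rho$ of sizes $n+O(n^{0.6})$. These in turn lie between Poisson processes of the same form.

Let $h_i$ be the number of $i'\le i$ with $w(i')\le j$. Given $w(1),\dots,w(i)$, the value $w(i+1)$ is the $l$th smallest unused one with probability proportional to $q^l$. So $h_{i+1}=h_i+1$ with probability $(1-q^{j-h_i})/(1-q^{n-i})$, and
\[\E\big(q^{h_{i+1}}-q^j\mid w(1),\dots,w(i)\big)=\Big(1-\frac{1-q}{1-q^{n-i}}\Big)\,(q^{h_i}-q^j).\]
Iterating gives $\E\,q^{h_i}=q^{n\Phi(i/n,\,j/n)}$. The factors on the right lie in $[0,1]$, and the increments of $q^{h_i}$ are $O(|1-q|)$. By Azuma's inequality, outside an event of probability $O(n^{-3})$,
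\begin{equation}\label{az}
h_i=n\,\Phi(i/n,j/n)+O(n^{0.55})\qquad\mbox{for all }i,j.
\end{equation}

Take points $P_1,\dots,P_n$ in the unit square with joint density proportional to $q$ raised to the number of discordant pairs. They induce a Mallows permutation, and each set of coordinates is a uniform sample. The conditional density of $P_k$ given all the other points is proportional to $q^{d(u,v)}$, where $d(u,v)$ is the number of them discordant with $(u,v)$.

By (\ref{az}) and the usual bound for uniform empirical distribution functions,
\[d=n(u+v-2\Phi)+O(n^{0.55})\]
uniformly, outside an event $E_k$ that depends only on the other points and has probability $O(n^{-3})$. By (\ref{mf}) the conditional density is $\rho\,(1+O(n^{-0.45}))$ off $E_k$, and it is always $O(\rho)$.

The conditional density $f_k$ of $P_k$ given $P_1,\dots,P_{k-1}$ is an average of these densities. By Markov's inequality, with probability $1-O(1/n)$ we have $\Pr(E_k\mid P_1,\dots,P_{k-1})\le1/n$ for all $k$. Then every $f_k$ lies between $(1-\eps)\rho$ and $(1+\eps)\rho$, where $\eps=n^{-0.4}$.

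As long as these bounds hold we may generate the $P_k$ by rejection. Take independent proposals $Q_i$ with density $\rho$ and independent uniform variables $U_i$. Accept $Q_i$ as the next point $P_k$ if
\[U_i\le\frac{f_k(Q_i)}{(1+\eps)\,\rho(Q_i)}.\]
Every proposal examined with $U_i\le(1-\eps)/(1+\eps)$ is accepted. So, with probability tending to one, the Mallows sample contains at least $n(1-3\eps)$ independent points with density $\rho$, and it is contained in the first $n(1+3\eps)$ proposals. This is the required comparison, and Theorem 4 follows.

\end{document}
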